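\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CN}{\mathbb{C}^n}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Projections on nonsmooth convex domains]{Norm inequalities for the Szeg\H{o} and Bergman projections on nonsmooth convex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32A25; 32A50; 32F45; 42B20.}
\keywords{Szeg\H{o} projection; Bergman projection; convex domain; local mean oscillation; Muckenhoupt weight.}

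\begin{abstract}
We study the Szeg\H{o} and Bergman projections of bounded convex domains in $\CN$ whose boundary has fewer than two derivatives. Finite type is replaced by a doubling condition, which holds whenever the Kobayashi metric is Gromov hyperbolic. If the boundary is $C^1$, we prove that both projections are bounded on $L^p$ for all $1<p<\infty$. If it is $C^{1,\alpha}$, we also obtain pointwise kernel estimates, weak type $(1,1)$ and sharp weighted inequalities. This solves the $L^p$ regularity problem on the $C^{1,\alpha}$ model domains of Lanzani and Stein, where the Cauchy--Leray integral is unbounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\CN$ be a bounded domain with boundary $M$, and let $\sigma$ and $V$ denote surface measure and volume. The Szeg\H{o} projection is the orthogonal projection of $L^2(M,\sigma)$ onto the Hardy space $H^2$. The Bergman projection is that of $L^2(D,V)$ onto the Bergman space $A^2$. Our subject is the amount of boundary smoothness needed for their $L^p$ theory. For simply connected planar domains, a $C^1$ boundary gives boundedness for all $1<p<\infty$; see \cite{LS1}. From now on $n\geq2$.

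Phong and Stein \cite{PS} treated smooth strongly pseudoconvex domains, and Bonami and Lohou\'e \cite{BL} treated a class of complex ellipsoids. For convex domains the basic result is due to McNeal \cite{Mc} and McNeal and Stein \cite{MS1,MS2}.

\medskip
\noindent\textbf{Theorem A.} If $D$ is convex, of class $C^\infty$ and of finite type, then both projections are bounded on $L^p$ for $1<p<\infty$.
\medskip

Sharp weighted bounds for the Bergman projection on such domains are in \cite{HWW}. When the Levi form is nondegenerate, Lanzani and Stein \cite{LS2,LS3} lowered the smoothness to two derivatives.

\medskip
\noindent\textbf{Theorem B.} If $D$ is strongly pseudoconvex and of class $C^2$, then both projections are bounded on $L^p$ for $1<p<\infty$.
\medskip

For strongly pseudoconvex domains of class $C^3$ (Szeg\H{o}) or $C^4$ (Bergman), weighted and weak type estimates were proved in \cite{WW,SW}. In class $C^2$, Duong, Lanzani, Li and Wick \cite{DLLW} bounded the Szeg\H{o} projection on $L^2_\omega$ by any power greater than $2$ of $[\omega]_{A_2}$.

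Theorem B and these refinements compare the projection with an explicit Cauchy-type integral. That route meets an obstruction below $C^{1,1}$. On the convex $C^{1,a-1}$ domains
\begin{equation}\label{model}
\{z\in\mathbb C^2:|\re z_1|^a+|\im z_1|^2+|z_2|^2<1\},\qquad 1<a<2,
\end{equation}
the Cauchy--Leray integral is unbounded on every $L^p$ \cite{LS4}. Lanzani and Stein \cite{LS5} ask which regularity and geometric conditions give $L^p$ bounds for the Szeg\H{o} projection. The introduction of \cite{DLLW} lists the problem for the domains \eqref{model} as unsolved.

We solve it for a class containing both \eqref{model} and the domains of Theorem A. Let $D$ be bounded and convex with $0\in D$, and let $\rho(z)=\inf\{t>0:z\in tD\}$. For $\xi\in M$, $v\in\CN$ and $r>0$ put
$$\Delta_\xi(v)=\max_{\lambda\in\mathbb C,\,|\lambda|\leq1}\rho(\xi+\lambda v)-1,\qquad B(\xi,r)=\{z\in\CN:\Delta_\xi(z-\xi)<r\}.$$

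\begin{definition}
The domain $D$ is \emph{doubling} if there is an integer $m\geq1$ such that
$$\Delta_\xi(2v)\leq2^m\Delta_\xi(v),\qquad \xi\in M,\ v\in\CN.$$
We then write $\kappa=1/m$.
\end{definition}

This is a form of finite type that involves no derivatives. To treat the two projections together, let $(X,\mu,\HH)$ be either $(M,\sigma,H^2)$ or $(D,V,A^2)$. Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $\HH$. Our first main result is the following.

\begin{theorem}\label{Main1}
Let $D$ be a doubling convex domain with $C^1$ boundary. Then $\Pi$ is bounded on $L^p(\mu)$ for every $1<p<\infty$.
\end{theorem}

Thus the boundary smoothness that suffices in the plane suffices here too. For the second result, put $Q(\xi,r)=X\cap B(\xi,r)$ and
$$d(z,w)=\inf\{r:z,w\in B(\xi,r)\text{ for some }\xi\in M\},\qquad z,w\in\overline D.$$
Let $\Lambda(z,w)=\mu(Q(\xi,r))$, where $r=2d(z,w)$ and $B(\xi,r)$ contains $z,w$. Different choices of $\xi$ give comparable values. For a weight $\omega$ on $X$ set
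$$[\omega]_p=\sup_{Q=Q(\xi,r)}\Big(\frac1{\mu(Q)}\int_Q\omega\,d\mu\Big)\Big(\frac1{\mu(Q)}\int_Q\omega^{-1/(p-1)}d\mu\Big)^{p-1}.$$
This is the Muckenhoupt constant when $X=M$ and the B\'ekoll\'e--Bonami constant when $X=D$. Let $K$ be the reproducing kernel of $\HH$. When $X=M$ we use its boundary values off the diagonal.

\begin{theorem}\label{Main2}
Let $D$ be a doubling convex domain with $C^{1,\alpha}$ boundary, $0<\alpha\leq1$, and let $\beta=\alpha\kappa/4$.
\begin{description}
\item[(i)] There are $c,C>0$ such that, for $z,z',w\in X$,
$$|K(z,w)|\leq\frac C{\Lambda(z,w)},\qquad |K(z,w)-K(z',w)|\leq\frac C{\Lambda(z,w)}\Big(\frac{d(z,z')}{d(z,w)}\Big)^\beta,$$
the second estimate holding when $d(z,z')\leq c\,d(z,w)$.
\item[(ii)] $\Pi$ is of weak type $(1,1)$, and for $1<p<\infty$,
$$\|\Pi h\|_{L^p_\omega}\leq C[\omega]_p^{\max\{1,1/(p-1)\}}\|h\|_{L^p_\omega},$$
where $C$ depends only on $D$ and $p$. The exponent cannot be lowered, even for the ball.
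\end{description}
\end{theorem}

\begin{corollary}\label{Mcor}
\leavevmode
\begin{description}
\item[(i)] Theorem \ref{Main1} holds for every bounded convex $C^1$ domain whose Kobayashi metric is Gromov hyperbolic. Theorem \ref{Main2} holds if such a domain is $C^{1,\alpha}$.
\item[(ii)] Both theorems hold for $\{\sum_{i=1}^{2n}|x_i|^{a_i}<1\}$, where $x_i$ are the real coordinates of $\CN$ and $1<a_i<\infty$. In particular, they hold for \eqref{model}.
\end{description}
\end{corollary}

By Zimmer \cite{Z1}, a smooth bounded convex domain is Gromov hyperbolic exactly when it has finite type. So part (i) replaces $C^\infty$ by $C^1$ in Theorem A. We make no claim for nonconvex domains or for domains that are not doubling.

Part of our argument resembles the approach of Pang, Wang, Xu and Zhang \cite{PWXZ} to square functions on the ball. They estimate the local mean oscillation of a complex-analytic operator on nonisotropic balls, and then sum the oscillations by Lerner's formula \cite{Le}. Their oscillation bound comes from an explicit kernel. We have no such kernel, and we use the next lemma instead. Write
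$$\langle f\rangle_{\xi,r}=\Big(\frac1{\mu(Q(\xi,r))}\int_{Q(\xi,r)}|f|^2d\mu\Big)^{1/2},\qquad \osc_{\xi,r}f=\inf_{c\in\mathbb C}\langle f-c\rangle_{\xi,r}.$$

\begin{lemma}\label{Key}
Let $D$ be as in Theorem \ref{Main1}. For every $\varepsilon>0$ there is $A\geq1$ such that
\begin{equation}\label{key}
\osc_{\xi,r}f\leq\varepsilon\sup_{R\geq1}R^{-\kappa/2}\langle u\rangle_{\xi,Rr}+A^{n+1}\langle u-f\rangle_{\xi,Ar}
\end{equation}
for all $\xi\in M$, $0<r\leq1/A$, $f\in\HH$ and $u\in\HH^\perp$.
\end{lemma}

We prove the lemma by rescaling. Since $M$ is $C^1$, every limit domain is invariant under a real line of translations. On such a domain we show that a slowly growing holomorphic function orthogonal to the decaying ones is constant.

The passage from a Liouville theorem to estimates is borrowed from elliptic theory \cite{Si}. So is the absorption of a small oscillation term in $L^p$; compare \cite{CP,Kr}. Affine rescaling of convex domains goes back to Frankel \cite{Fr}. The sets $B(\xi,r)$ play the role of McNeal's polydiscs \cite{Mc}, and our plurisubharmonic functions follow constructions in \cite{Mc,Z2}.

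The paper is arranged as follows. Section \ref{pre} collects the geometry and the dyadic tools. Section \ref{local} contains two local estimates for holomorphic functions. Lemma \ref{Key} is proved in Section \ref{prooflemma}, and Section \ref{kernel} derives the kernel bounds from it. The main results are completed in Section \ref{final}.

\section{Preliminaries}\label{pre}

\subsection{Notation}
Unless stated otherwise, $D$ is as in Theorem \ref{Main1}. Constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ may depend on $D$ and $p$, but not on centres or radii. The function $\rho$ is convex, Lipschitz, and $C^1$ away from $0$. Put $\delta=1-\rho$.

The space $\HH$ is the closure in $L^2(\mu)$ of $\mathcal O(\overline D)$, the functions holomorphic near $\overline D$. As usual, its elements are identified with holomorphic functions on $D$, and $f(t\,\cdot)\to f$ in $L^2(\mu)$ as $t\uparrow1$.

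\subsection{Nonisotropic balls}
The function $\Delta_\xi$ is convex, vanishes at $0$, and is invariant under multiplication by unimodular scalars. Convexity and doubling give
\begin{gather}
t\Delta_\xi(v)\leq\Delta_\xi(tv)\leq(2t)^m\Delta_\xi(v)\quad(t\geq1),\qquad \Delta_\xi(v+w)\lesssim\Delta_\xi(v)+\Delta_\xi(w),\label{g1}\\
\min\{|v|,|v|^m\}\lesssim\Delta_\xi(v)\lesssim|v|,\qquad|\delta(\xi+v)|\leq\Delta_\xi(v).\label{g2}
\end{gather}
For the lower bound in \eqref{g2}, use \eqref{g1} and the fact that $\Delta_\xi(v)\asymp|v|$ for large $|v|$.

Suppose $z\in B(\xi,r)\cap B(\eta,r)$. Apply the convexity of $\rho$ to
$$\xi+\lambda v=\tfrac12\big(\xi-(z-\xi)\big)+\tfrac14\big(\eta+2(z-\eta)\big)+\tfrac14(\eta+4\lambda v).$$
Together with \eqref{g1}, this gives
\begin{equation}\label{engulf}
\Delta_\xi(v)\lesssim r+\Delta_\eta(v),\qquad B(\eta,r)\subset B(\xi,Cr).
\end{equation}
Hence $d$ satisfies a quasi-triangle inequality. Moreover $d(z,\xi)\asymp\Delta_\xi(z-\xi)$ and $d(z,z)\asymp\delta(z)$ for $z\in\overline D$ and $\xi\in M$.

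By \eqref{g1}, $V(B(\xi,Rr))\leq R^{2n}V(B(\xi,r))$ for $R\geq1$. Let $r\leq1$. The map $z\mapsto z/(1+r)$ sends $B(\xi,r)$ into $D\cap B(\xi,Cr)$. If $\eta\in M$, $0\leq t\leq r$, and one of $\eta$, $(1-t)\eta$ lies in $B(\xi,r)$, then the other lies in $B(\xi,Cr)$. Polar coordinates therefore give
\begin{equation}\label{vol}
V(D\cap B(\xi,r))\asymp V(B(\xi,r))\asymp r\sigma(M\cap B(\xi,r)),\qquad 0<r\leq1.
\end{equation}
In particular,
\begin{equation}\label{doub}
\mu(Q(\xi,Rr))\lesssim R^{2n}\mu(Q(\xi,r)),\qquad r>0,\ R\geq1.
\end{equation}
So $(M,d,\sigma)$ is a space of homogeneous type. By \eqref{engulf}, \eqref{doub} and the Vitali argument, the maximal function
$$\mathcal Mh(z)=\sup\{\langle h\rangle_{\xi,r}:z\in Q(\xi,r)\}$$
is bounded on $L^p(\mu)$ for $p>2$.

\subsection{Adapted coordinates}\label{coord}
Let $\mathscr L$ be the compact set of complex linear functionals $\ell$ with $\re\ell\leq1$ on $(1+r)D-\xi$. The norm $|v|_{\xi,r}=\max_{\ell\in\mathscr L}|\ell(v)|$ has open unit ball $B(\xi,r)-\xi$. Choose $\ell_1,\dots,\ell_n\in\mathscr L$ whose determinant has maximal modulus. By Cramer's rule,
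\begin{equation}\label{auer}
\max_j|\ell_j(v)|\leq|v|_{\xi,r}\leq\sum_j|\ell_j(v)|.
\end{equation}
We call $\zeta_j=\ell_j(z-\xi)$ coordinates adapted to $(\xi,r)$. They satisfy $\re\zeta_j<1$ on $(1+r)D$. This construction does not use doubling.

From \eqref{g1} we get
\begin{equation}\label{norms}
\tfrac12(r/t)^\kappa|v|_{\xi,r}\leq|v|_{\xi,t}\leq(r/t)|v|_{\xi,r},\qquad0<t\leq r.
\end{equation}
By \eqref{engulf}, $|v|_{\xi,r}\asymp|v|_{\eta,r}$ when $B(\xi,r)$ meets $B(\eta,r)$. A convex function bounded on a ball is Lipschitz on the half ball. Hence, for each fixed $C$,
\begin{equation}\label{lip}
|\rho(z)-\rho(w)|\lesssim r|z-w|_{\xi,r},\qquad z,w\in B(\xi,Cr).
\end{equation}

On $\overline D$ we have $|2-\zeta_j|\geq\max\{1,|\zeta_j|\}$. So the polynomial $Y_{\xi,r}=\prod_j(2-\zeta_j)^{m(n+1)}$ satisfies
\begin{equation}\label{Y}
|Y_{\xi,r}(z)|^2\gtrsim\Big(1+\frac{\Delta_\xi(z-\xi)}r\Big)^{2n+2}\ \text{ on }\overline D,\qquad|Y_{\xi,r}|\lesssim1\ \text{ on }B(\xi,r).
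\end{equation}
Fix a smooth convex function $\Gamma$ that vanishes on $(-\infty,-2n]$ and has positive derivative elsewhere. Put
$$\Psi_{\xi,r}=\Gamma\Big(\sum_j\big(|2-\zeta_j|^{-2}-\log|2-\zeta_j|\big)\Big).$$
This function is smooth and plurisubharmonic near $\overline D$, and $0\leq\Psi_{\xi,r}\lesssim1$ there. It vanishes near $\overline D\setminus B(\xi,C_0r)$ for a fixed $C_0\geq1$. Its complex Hessian in the direction $v$ is $\lesssim|v|^2_{\xi,r}$ on $\overline D$ and $\gtrsim|v|^2_{\xi,r}$ on $B(\xi,r)$.

Since $d\rho(\xi)\xi=1$, by \eqref{g2} we may fix $r_0\in(0,1)$ such that $\rho(z)\geq1/2$ and $d\rho(z)\xi\geq1/2$ for all $\xi\in M$ and $z\in B(\xi,C_0r_0)$.

\subsection{Dyadic systems}
By \cite{HK}, there are $\tau\in(0,1)$ and nested partitions $\mathscr D_j$ of $M$, $j\geq0$, with $\mathscr D_0=\{M\}$ and
$$M\cap B(\xi_I,c\tau^j)\subset I\subset B(\xi_I,C\tau^j),\qquad I\in\mathscr D_j.$$
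One can choose finitely many such systems so that every ball of $M$ lies in a cube of comparable size from one of them.

The \emph{tent} over $I\in\mathscr D_j$ is $\widehat I=\{(1-t)\eta:\eta\in I,\ 0<t<\tau^j\}$, and its \emph{top} is $\widehat I\cap\{\delta\geq\tau^{j+1}\}$. Both have volume comparable to $\tau^j\sigma(I)$.

Fix one system. If $X=M$, let $\mathscr P_j=\mathscr D_j$. If $X=D$, let $\mathscr P_j$ consist of the tents of generation $j$ and the tops of earlier generations. These are nested finite partitions of $X$, up to the origin. We call their members \emph{cells}. Every cell has measure comparable to that of its parent.

\subsection{Local mean oscillation formula}
A family $\mathcal S$ of cells is \emph{sparse} if there are disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $\mu(E_Q)\geq c\mu(Q)$. Let $G_Q$ be the mean of $G$ on $Q$. Put $o(G;Q)=|G-G_Q|_Q$ and $G^\#=\sup_Qo(G;Q)1_Q$, the supremum being over cells. We need the following elementary form of the formula in \cite{Le}, and the Fefferman--Stein inequality that it implies.

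\begin{lemma}\label{LMO}
If $G$ is constant on the cells of some $\mathscr P_j$, there is a sparse family $\mathcal S$ with
$$|G-G_X|\lesssim\sum_{Q\in\mathcal S}o(G;Q)1_Q.$$
Consequently $\|G\|_p\lesssim\|G\|_1+\|G^\#\|_p$ for $1<p<\infty$, uniformly in $j$.
\end{lemma}

\begin{proof}
In a cell $Q$, select the maximal cells $Q'$ with $|G-G_Q|_{Q'}>2o(G;Q)$. They cover at most half of $Q$. Outside them $|G-G_Q|\leq2o(G;Q)$, and maximality gives $|G_{Q'}-G_Q|\lesssim o(G;Q)$. Iteration from $Q=X$ proves the formula.

Now let $g\geq0$ and let $g^\star=\sup_Qg_Q1_Q$. Then
$$\sum_{Q\in\mathcal S}o(G;Q)\int_Qg\,d\mu\lesssim\sum_{Q\in\mathcal S}\int_{E_Q}G^\#g^\star d\mu\lesssim\|G^\#\|_p\|g\|_{p'}.\qedhere$$
\end{proof}

\section{Local estimates for holomorphic functions}\label{local}

For $E\subset\CN$ define
$$N(f;E)=\begin{cases}\displaystyle\sup_{0<t<1}\int_{E\cap\{\delta=t\}}|f|^2d\sigma,&X=M,\\[8pt]\displaystyle\int_{E\cap D}|f|^2dV,&X=D.\end{cases}$$
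The first estimate is a local Lelong--Jensen inequality. It uses $n\geq2$.

\begin{lemma}\label{Hardy}
Let $r\leq r_0$. If $f\in\HH$, or if $f$ is holomorphic near $\overline D\cap\overline{B(\xi,C_0r)}$, then
$$N(f;B(\xi,r))\lesssim\int_{Q(\xi,C_0r)}|f|^2d\mu.$$
\end{lemma}

\begin{proof}
Only $X=M$ needs proof, and by density only the second kind of $f$. Work in adapted coordinates. With $\Psi=\Psi_{\xi,r}$, put
$$a_{ij}=\Big(\sum_l\partial_l\db_l\Psi\Big)1_{\{i=j\}}-\partial_j\db_i\Psi,\qquad L=\sum_{i,j}a_{ij}\partial_i\db_j.$$
Each eigenvalue of $(a_{ij})$ is a sum of $n-1$ eigenvalues of the Hessian of $\Psi$. So on $\overline D$ this matrix is nonnegative, bounded and supported in $B(\xi,C_0r)$, and it is comparable to the identity on $B(\xi,r)$. Also $\sum_i\partial_ia_{ij}=\sum_j\db_ja_{ij}=0$. Set
$$J(t)=\int_{\{\delta=t\}}|f|^2\sum_{i,j}a_{ij}\,\partial_i\rho\,\db_j\rho\,\frac{d\sigma}{|\nabla\rho|}.$$
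If $\rho$ is smooth, two integrations by parts give
$$J(t)=\int_{\{\delta>t\}}\big(|f|^2L\rho+(\delta-t)L|f|^2\big)\,dV.$$
Both terms are nonnegative, so $J(t)\leq J(0)$. This inequality involves only first derivatives of $\rho$. It therefore follows in general by mollifying $\rho$.

On $B(\xi,C_0r)$ we have $|\nabla_\zeta\rho|\asymp r$. The upper bound is \eqref{lip}. The lower bound holds because $d\rho(z)(r\xi)\geq r/2$ and $|r\xi|_{\xi,r}\lesssim1$. Finally, a linear change of coordinates multiplies all the measures $d\sigma/|\nabla\rho|$ by the same constant. The lemma follows.
\end{proof}

Suppose $z\in B(\xi,r)$ and $\delta(z)\geq\theta r$. By \eqref{lip}, the set $\{z+v:|v|_{\xi,r}<c\theta\}$ lies in $B(\xi,Cr)\cap\{\delta>\theta r/2\}$. The mean value inequality on this set, \eqref{vol} and Lemma \ref{Hardy} give
\begin{equation}\label{mean}
|f(z)|\leq C_\theta\langle f\rangle_{\xi,Cr},\qquad f\in\HH.
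\end{equation}
When $r\gtrsim r_0$, we take $C$ so large that $Q(\xi,Cr)=X$, and \eqref{mean} is the boundedness of point evaluations.

The second estimate says that a holomorphic function concentrated near $M$ can be cut off at small cost. For $X=M$ we use the device of Berndtsson and Charpentier \cite{BC}; see \cite{Be,CF} for related boundary estimates.

We quote H\"ormander's theorem in the form given in the appendix of \cite{Bl}. Let $\Phi$ be plurisubharmonic on $D$, let $U\geq0$ be locally bounded, and let $\gamma$ be a $\db$-closed $(0,1)$-form in $L^2_{\rm loc}$ with $i\bar\gamma\wedge\gamma\leq U\,i\partial\db\Phi$. Then the minimal solution of $\db u=\gamma$ satisfies
\begin{equation}\label{Hor}
\int_D|u|^2e^{-\Phi}dV\leq\int_DUe^{-\Phi}dV.
\end{equation}

\begin{lemma}\label{Cut}
Let $r\leq r_0$ and $0<\theta\leq1$. Let $\chi$ be supported in $B(\xi,r)$ and satisfy $|\chi(z)-\chi(w)|\lesssim|z-w|_{\xi,r}$. Put $E=\supp\nabla\chi$. If $f$ is holomorphic near $\overline D\cap\supp\chi$, there is $g\in\mathcal O(\overline D)$ with
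$$\int_X|\chi f-g|^2|Y_{\xi,r}|^2d\mu\lesssim\theta^\kappa N(f;E)+N(f;E\cap\{\delta\geq\theta r\}).$$
\end{lemma}

\begin{proof}
For $t\leq r$ choose a maximal disjoint family of balls $B(\eta_i,t)$. By \eqref{engulf}, the balls $B(\eta_i,Ct)$ cover $D\cap\{\delta\leq t\}$, and the balls $B(\eta_i,C_0Ct)$ have bounded overlap. So $G_t=\sum_i\Psi_{\eta_i,Ct}$ is plurisubharmonic and uniformly bounded on $D$. By \eqref{norms}, its Hessian is $\gtrsim(r/t)^{2\kappa}|v|_{\xi,r}^2$ on $D\cap B(\xi,r)\cap\{\delta\leq t\}$.

Write $Y=Y_{\xi,r}$ and
$$\Phi_0=\sum_{j\geq0}2^{-j\kappa}G_{2^{-j}r}-\log|Y|^2.$$
Then $\Phi_0$ is plurisubharmonic and $e^{-\Phi_0}\asymp|Y|^2$. On $D\cap B(\xi,r)$ its Hessian is $\gtrsim(r/\delta)^\kappa|v|^2_{\xi,r}$ in the sense of currents. With $h=\chi f$ and $\gamma=\db h$, we obtain
$$i\bar\gamma\wedge\gamma\leq U\,i\partial\db\Phi_0,\qquad U=C|f|^2(\delta/r)^\kappa1_E.$$

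Let $I=\int_DU\,dV$ if $X=D$, and $I=\int_DU\delta^{-1}dV$ if $X=M$. Splitting at $\delta=\theta r$ shows that $I$ is at most a constant times the right side in the lemma. If $I=0$, then $h$ is holomorphic on $D$ and vanishes near $0$, so we take $g=0$. Assume $I>0$.

If $X=D$, then \eqref{Hor} gives $g_0\in A^2$ with $\int_D|h-g_0|^2|Y|^2dV\lesssim I$. We take $g=g_0(t\,\cdot)$ with $t$ close to $1$.

Let $X=M$. For small $s>0$ put
$$x=s+\delta,\qquad\Phi=\Phi_0-\log x,\qquad q=\frac{2x-s}{2x^2},\qquad\vartheta=1-\frac s{2x-s}\in[0,1).$$
Let $g_0$ be the projection of $h$ onto $A^2$ in $L^2(qe^{-\Phi}dV)$, and let $u=h-g_0$. Then $qu$ is orthogonal to $A^2$ in $L^2(e^{-\Phi}dV)$. Thus it is the minimal solution for the datum
$$\db(qu)=q\big(\gamma-\vartheta u\,x^{-1}\db x\big).$$
Since $x$ is concave, $i\partial\db\Phi\geq i\partial\db\Phi_0+x^{-2}i\partial x\wedge\db x$. The Cauchy--Schwarz inequality and \eqref{Hor} give
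$$\int_Dq^2|u|^2e^{-\Phi}dV\leq\int_Dq^2\big(U+\vartheta^2|u|^2\big)e^{-\Phi}dV.$$
All these integrals are finite. Moreover $q^2e^{-\Phi}\asymp|Y|^2/x$ and $1-\vartheta^2\geq s/(2x)$. It follows that
$$\frac1s\int_{D\cap\{\delta<s\}}|u|^2|Y|^2dV\lesssim\int_D\frac s{x^2}|u|^2|Y|^2dV\lesssim I.$$
Hence $\int_M|(uY)(t\eta)|^2d\sigma(\eta)\lesssim I$ for some $t\in(1-s,1)$. As $s\to0$, we have $h(t\,\cdot)\to h$ and $Y(t\,\cdot)/Y\to1$ uniformly on $M$. So $g=g_0(t\,\cdot)$ works when $s$ is small enough.
\end{proof}

\section{Proof of Lemma \ref{Key}}\label{prooflemma}

Fix $\varepsilon>0$; constants in this section may depend on it. Suppose that \eqref{key} fails for every $A=k\in\mathbb N$. By density and homogeneity there are $\xi_k\in M$, $r_k\leq1/k$, $u_k\in\HH^\perp$ and $f_k\in\mathcal O(\overline D)$ such that, for every $R\geq1$,
\begin{equation}\label{bad}
\osc_{\xi_k,r_k}f_k=1,\qquad\langle u_k\rangle_{\xi_k,Rr_k}\leq R^{\kappa/2}/\varepsilon,\qquad\langle u_k-f_k\rangle_{\xi_k,Rr_k}\to0.
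\end{equation}
The last assertion follows from \eqref{doub}. We pass to subsequences freely.

\subsection{The limit domain}
The vector $e_k=r_k\nabla\rho(\xi_k)/|\nabla\rho(\xi_k)|^2$ satisfies $\Delta_{\xi_k}(e_k)\asymp r_k$, so $|e_k|_{\xi_k,r_k}\asymp1$. Compose the adapted coordinates with a unitary map and a dilation by a factor comparable to $1$. We obtain complex affine coordinates $\zeta=(\zeta',t+iy)$ with $|\zeta|\asymp|z-\xi_k|_{\xi_k,r_k}$, in which $e_k$ is $(0,-i)$. All functions are now written in these coordinates, and we set $x=(\zeta',t)$.

Put
$$\rho_k=(\rho-1)/r_k,\qquad\Omega_k=\{\rho_k<0\},\qquad\Delta_k(\zeta)=\max_{|\lambda|\leq1}\rho_k(\lambda\zeta).$$
The functions $\rho_k$ are convex, and $|\rho_k|\leq\Delta_k\lesssim(1+|\zeta|)^m$. For bounded $\zeta$ we have $|z-\xi_k|\lesssim r_k^\kappa$. The uniform continuity of $\nabla\rho$ near $M$ therefore gives $\partial_y\rho_k\to-1$ and $\partial_t\rho_k\to0$ locally uniformly. Thus
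$$\rho_k\to\phi(\zeta')-y,\qquad\Delta_k\to\Delta$$
locally uniformly, where $\phi$ is a finite convex function and $\phi(0)=0$.

Let $\Omega=\{y>\phi(\zeta')\}$ and $B_R=\{\Delta<R\}$. The function $\Delta$ satisfies \eqref{g1}, and $\Delta(0,\lambda)=|\lambda|$. For $R\geq1$ the set $B_R$ is bounded and contains $\{|\zeta|<cR^\kappa\}$. For fixed $R$ and large $k$,
$$\overline{B_{R/2}}\subset\{\Delta_k<R\}\subset B_{2R},$$
and the middle set is the image of $B(\xi_k,Rr_k)$.

If $X=D$, let $\mu_k$ and $\mu_\infty$ be volume on $\Omega_k$ and on $\Omega$. Suppose $X=M$. On bounded sets the level sets $\{\rho_k=-s\}$ are $C^1$ graphs over $x$, converging uniformly to $\{y=\phi+s\}$. The measure $d\sigma/|\nabla\rho|$ becomes a constant multiple of $dx/|\partial_y\rho_k|$. So, after multiplication by a constant depending only on $k$, the original surface measures become $(1+o(1))dx$ on bounded sets. Let $\mu_k$ be this normalized measure on $\partial\Omega_k$, and let $\mu_\infty$ be $dx$ on $\partial\Omega$.

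Let $N_k$ and $N_\infty$ be the corresponding versions of $N$. We use two consequences of the convergence. If $g_k\to g$ locally uniformly in $\Omega$ and $E$ is open, then $N_\infty(g;E)\leq\liminf N_k(g_k;E)$. If $h$ is continuous near $\overline\Omega$, $E$ is compact and $E'\supset E$ is open, then $\limsup N_k(h;E)\leq N_\infty(h;E')$.

For $s>0$ write $g^s(\zeta)=g(\zeta',\zeta_n+is)$.

\begin{lemma}\label{Limit}
Let $g_k\in\mathcal O(\overline{\Omega_k})$, with $\int_{B_R}|g_k|^2d\mu_k$ bounded for each $R$. Along a subsequence, $g_k\to g$ locally uniformly in $\Omega$, and $g_k\,d\mu_k\to g^*d\mu_\infty$ weakly as Radon measures, where $g^*\in L^2_{\rm loc}(\mu_\infty)$. Moreover $g^s\to g^*$ weakly in $L^2_{\rm loc}(\mu_\infty)$ as $s\downarrow0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Hardy}, $N_k(g_k;B_R)$ is bounded for large $k$. So $g$ and $g^*$ exist, and $N_\infty(g;B_R)<\infty$. If $X=D$, then $g^*=g$ and the last claim is clear.

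Let $X=M$, and write $\partial\Omega_k$ locally as $y=\phi_k(x)$. Then $\partial_t\phi_k\to0$ locally uniformly. The function $G_k(x,s)=g_k(\zeta',t+i\phi_k(x)+is)$ satisfies $(1+i\partial_t\phi_k)\partial_sG_k=i\partial_tG_k$. For $\psi\in C_c^\infty$ and $s<1$, this gives
$$\int(1+i\partial_t\phi_k)\big(G_k(x,s)-G_k(x,0)\big)\psi\,dx=-i\int_0^s\!\!\int G_k(x,s')\,\partial_t\psi\,dx\,ds'.$$
By the Cauchy--Schwarz inequality, the right side is $O(s^{1/2})$ uniformly in $k$. Hence $\int(g^s-g^*)\psi\,dx=O(s^{1/2})$. Since $g^s$ is bounded in $L^2_{\rm loc}(\mu_\infty)$, the claim follows.
\end{proof}

Let $(f,f^*)$ be the limit of $f_k$ given by this lemma. From \eqref{doub}, \eqref{bad}, Lemma \ref{Hardy} and $\kappa\leq1$ we get, for $R\geq1$,
\begin{equation}\label{growth}
\int\frac{|u_k|^2d\mu_k}{(1+\Delta_k/R)^{2n+2}}+\int_{B_R}|f^*|^2d\mu_\infty+N_\infty(f;B_R)\lesssim R^{2n+1}.
\end{equation}
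If $\zeta\in B_R$, the point $(\zeta',\zeta_n+2iR)$ lies in $B_{CR}$ and satisfies $y-\phi>R$. So \eqref{mean} and \eqref{bad} give
\begin{equation}\label{slow}
|f(\zeta',\zeta_n+2iR)|\lesssim R^{\kappa/2},\qquad\zeta\in B_R,\ R\geq1.
\end{equation}

\subsection{Orthogonality in the limit}
Put $\chi_R=\min\{1,(2-4\Delta/R)_+\}$. It equals $1$ on $B_{R/4}$ and vanishes outside $B_{R/2}$. Its gradient is supported in $E_R=\overline{B_{R/2}}\setminus B_{R/4}$.

As in \eqref{lip}, the convexity of $\Delta$ shows that $\chi_R$ is admissible in Lemma \ref{Cut} at $(\xi_k,Rr_k)$ for large $k$, with a constant independent of $R$. Since $u_k\perp\HH$, that lemma, \eqref{Y} and \eqref{growth} yield
\begin{equation}\label{orth}
\Big|\int u_k\chi_R\bar h\,d\mu_k\Big|^2\lesssim R^{2n+1}\big(\theta^\kappa N_k(h;E_R)+N_k(h;E_R\cap\{\rho_k\leq-\theta R\})\big)
\end{equation}
for $0<\theta\leq1$ and every $h$ holomorphic near $\overline{\Omega_k}\cap\overline{B_{R/2}}$.

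Call $(g,g^*)$ a \emph{test pair} if $g$ is holomorphic on $\Omega$, $g^s\to g^*$ weakly in $L^2_{\rm loc}(\mu_\infty)$, and
\begin{equation}\label{test}
\int|g^*|^2(1+\Delta)^{2n+2}d\mu_\infty<\infty,\qquad N_\infty(g;B_{CR}\setminus\overline{B_{R/C}})=O(R^{-2n-2})
\end{equation}
as $R\to\infty$, for each $C>1$.

\begin{lemma}\label{Orth}
For every test pair and every $a\in\mathbb R$,
$$\int f^*(\zeta',\zeta_n+a)\,\overline{g^*(\zeta)}\,d\mu_\infty(\zeta)=0.$$
\end{lemma}

\begin{proof}
Real translations of $\zeta_n$ preserve $\Omega$, $\mu_\infty$ and, by \eqref{g1}, the class of test pairs. So we may assume $a=0$. Apply \eqref{orth} to $h=g^s$ with $\theta=1$. Let $k\to\infty$ and then $s\to0$. By \eqref{test},
$$\Big|\int f^*\chi_R\overline{g^*}\,d\mu_\infty\Big|^2=O(R^{-1}).$$
The function $f^*\overline{g^*}$ is integrable by \eqref{growth} and \eqref{test}. Let $R\to\infty$.
\end{proof}

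\subsection{A Liouville theorem}

\begin{lemma}\label{Liou}
The function $f$ is constant.
\end{lemma}

\begin{proof}
Fix $\psi\in C_c^\infty(\mathbb R)$; constants may now depend on $\psi$. Put
$$F(\zeta)=\int f(\zeta',\zeta_n+a)\psi^{(2n+2)}(a)\,da=\int(\partial_n^{2n+2}f)(\zeta',\zeta_n+a)\psi(a)\,da.$$
Define $F^*$ from $f^*$ by the first formula, and let $e(R)=\int_{B_R}|F^*|^2d\mu_\infty$. Then $e(R)\lesssim R^{2n+1}$ for $R\geq1$. By Lemma \ref{Orth}, $\int F^*\overline{g^*}d\mu_\infty=0$ for every test pair.

Moving one more derivative onto $\psi$ shows that $\partial_sF^s$ is bounded in $L^2_{\rm loc}(\mu_\infty)$ for $0<s<1$. Hence the weak convergence $F^s\to F^*$ is strong in $L^2_{\rm loc}(\mu_\infty)$. Apply Lemma \ref{Hardy} to $F^s$ on $\Omega_k$, and let $k\to\infty$ and then $s\to0$. We find
\begin{equation}\label{shallow}
N_\infty(F;B_R)\lesssim e(CR).
\end{equation}
Next use Cauchy's formula in $\zeta_n$ on circles of radius $R^{1/2}/4$. With Minkowski's inequality and \eqref{growth}, it gives, for $0<s<1\leq R$,
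\begin{equation}\label{deep}
N_\infty\big(F^s;B_R\cap\{y-\phi>R^{1/2}/2\}\big)\lesssim R^{-2n-2}N_\infty(f;B_{CR})\lesssim R^{-1}.
\end{equation}

Fix such $s$ and $R$. Apply Lemma \ref{Cut} to $\chi_RF^s$ at $(\xi_k,Rr_k)$, with $\theta=R^{-1/2}$, and write $Y_k=Y_{\xi_k,Rr_k}$. By \eqref{shallow} and \eqref{deep}, there are $g_k\in\mathcal O(\overline{\Omega_k})$ with
\begin{equation}\label{approx}
\limsup_k\int|\chi_RF^s-g_k|^2|Y_k|^2d\mu_k\lesssim R^{-\kappa/2}e(CR)+R^{-1}.
\end{equation}
In particular $\int|g_kY_k|^2d\mu_k$ is bounded. Let $(g,g^*)$ be a limit of $g_k$ as in Lemma \ref{Limit}.

This is a test pair. The first condition in \eqref{test} follows from \eqref{Y} and weak lower semicontinuity. For the second, Lemma \ref{Hardy} bounds $\limsup_kN_k(g_kY_k;B_{R'})$ independently of $R'$, and we apply \eqref{Y} on the annulus.

We may therefore subtract $g^*$ from $\chi_RF^s$ when pairing with $F^*$. By \eqref{Y}, \eqref{approx} and lower semicontinuity,
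$$\Big|\int F^*\chi_R\overline{F^s}\,d\mu_\infty\Big|^2\lesssim\big(R^{-\kappa/2}e(CR)+R^{-1}\big)\int\frac{|F^*|^2d\mu_\infty}{(1+\Delta/R)^{2n+2}}.$$
As $s\to0$, the left side tends to a number at least $e(R/4)^2$.

Suppose $e(R)=O(R^b)$ as $R\to\infty$, with $0\leq b\leq2n+1$. Then the last integral is $O(R^b)$, and we conclude that $e(R)=O(R^{b-\kappa/4})$. Starting from $b=2n+1$, we reach a negative exponent in finitely many steps. Since $e$ is nondecreasing, $e=0$. By \eqref{shallow}, $F=0$.

As $\psi$ was arbitrary, $\partial_n^{2n+2}f=0$. So for each $\zeta'$ the function $f(\zeta',\cdot)$ is a polynomial. By \eqref{slow} and $\kappa/2<1$, this polynomial is constant. Thus $f$ is an entire function of $\zeta'$ alone. By \eqref{slow} again, $|f|\lesssim R^{\kappa/2}$ for $|\zeta'|<cR^\kappa$. Hence $f$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Key}]
By Lemmas \ref{Liou} and \ref{Limit}, $f$ and $f^*$ equal the same constant $c$. Put $h_k=f_k-c$. Then
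$$\int\chi_8|h_k|^2d\mu_k=\int u_k\chi_8\overline{h_k}\,d\mu_k+\int(f_k-u_k)\chi_8\overline{h_k}\,d\mu_k-c\int\chi_8\overline{h_k}\,d\mu_k.$$
The last two terms tend to zero, by \eqref{bad} and weak convergence.

For the first term use \eqref{orth}. The numbers $N_k(h_k;E_8)$ are bounded, and $h_k\to0$ uniformly on compact subsets of $\Omega$. So the upper limit of its modulus is $O(\theta^{\kappa/2})$ for every $\theta$, and is therefore zero.

For large $k$ we have $\chi_8=1$ on $\{\Delta_k<1\}$, a set of $\mu_k$-measure comparable to $1$. Thus $\osc_{\xi_k,r_k}f_k\to0$, which contradicts \eqref{bad}.
\end{proof}

\section{Estimates for the kernels}\label{kernel}

In this section $M$ is $C^{1,\alpha}$ and $\beta=\alpha\kappa/4$. We first observe that the constant $1$ is close, near each $\xi\in M$, to an element of $\HH^\perp$.

Let $\varrho=\rho^2-1\in C^{1,\alpha}(\overline D)$. For $g\in\mathcal O(\overline D)$, integration by parts gives
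$$\int_D\partial_j\varrho\,\bar g\,dV=0,\qquad\int_M\frac{\partial_j\varrho}{|\nabla\varrho|}\,\bar g\,d\sigma=0.$$
Take a linear combination of the functions $\partial_j\varrho$ if $X=D$, and of $\partial_j\varrho/|\nabla\varrho|$ if $X=M$, with bounded coefficients and value $1$ at $\xi$. We obtain $b_\xi\in\HH^\perp$ with $|b_\xi(z)-1|\lesssim|z-\xi|^\alpha$. By \eqref{g2},
\begin{equation}\label{b}
\langle b_\xi-1\rangle_{\xi,s}\lesssim s^{2\beta},\qquad s>0.
\end{equation}

\begin{lemma}\label{Holder}
There is $c_0>0$ with the following property. Let $r\leq1$, $u\in\HH^\perp$, $f\in\HH$, and suppose $u=f$ on $Q(\xi,r)$. Then, for $z,z'\in D\cap B(\xi,c_0r)$,
$$|f(z)|+\Big(\frac r{d(z,z')}\Big)^\beta|f(z)-f(z')|\lesssim\mu(Q(\xi,r))^{-1/2}\|u\|_2.$$
\end{lemma}

\begin{proof}
By homogeneity it suffices to bound the left side by a constant when $\|u\|_2^2\leq\mu(Q(\xi,r))$. Let $a_s$ be the mean of $u$ on $Q(\xi,s)$, and put
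$$\Theta(s)=\sup_{t\geq s}(r/t)^\beta\osc_{\xi,t}u.$$
This function is finite and nonincreasing, and $\Theta(\theta r)\leq C_\theta$. Comparing means at successive doubled radii gives, for $s\leq r$ and $R\geq1$,
$$\langle u-a_s\rangle_{\xi,Rs}\lesssim\Theta(s)(Rs/r)^\beta,\qquad|a_s|\lesssim1+\Theta(s).$$

For $s\leq r/A$, apply Lemma \ref{Key} at radius $s$ to $f-a_s$ and $u-a_sb_\xi$. By \eqref{b} and $2\beta\leq\kappa/2$,
$$(r/s)^\beta\osc_{\xi,s}u\leq C\varepsilon\Theta(s)+C_\varepsilon s^\beta(1+\Theta(s)).$$
Choose $\varepsilon$ and then $\theta\leq1/A$ so that the right side is at most $\frac12\Theta(s)+1$ for $s\leq\theta r$. It follows that $\Theta(s)\leq\max\{C_\theta,\frac12\Theta(s)+1\}$. Hence $\Theta\lesssim1$.

The same argument applies on $Q(\eta,cr)\subset Q(\xi,r)$ for every $\eta\in M\cap B(\xi,cr)$. So the means of $f$ on $Q(\eta,s)$ converge, as $s\to0$, to a number $a(\eta)$ with
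$$|a(\eta)|\lesssim1,\qquad\langle f-a(\eta)\rangle_{\eta,s}\lesssim(s/r)^\beta\quad(s\leq cr).$$
Comparison on overlapping balls gives $|a(\eta)-a(\eta')|\lesssim(d(\eta,\eta')/r)^\beta$. By \eqref{mean}, $|f((1-t)\eta)-a(\eta)|\lesssim(t/r)^\beta$ when $t/r$ is small. Finally, if $z=(1-t)\eta$ and $z'=(1-t')\eta'$, then $t+t'+d(\eta,\eta')\lesssim d(z,z')$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2} (i)]
Let $r\leq1$, $Q=Q(\xi,r)$ and $z,z'\in D\cap B(\xi,c_0r)$. Let $k$ be either of the functions
$$K(\cdot,z),\qquad(r/d(z,z'))^\beta\big(K(\cdot,z)-K(\cdot,z')\big).$$
Denote the inner product of $L^2(\mu)$ by $(\cdot,\cdot)$. If $h$ vanishes on $Q$, apply Lemma \ref{Holder} to $u=\Pi h-h$ and $f=\Pi h$. This gives $|(h,k)|\lesssim\mu(Q)^{-1/2}\|h\|_2$, that is,
\begin{equation}\label{k1}
\|1_{X\setminus Q}k\|_2\lesssim\mu(Q)^{-1/2}.
\end{equation}
Next let $g\in\HH$ and $Q\subset E\subset X$. Apply the lemma to $u=1_Eg-\Pi(1_Eg)$ and $f=g-\Pi(1_Eg)$. We get
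\begin{equation}\label{k2}
|(1_{X\setminus E}\,g,k)|\lesssim\mu(Q)^{-1/2}\|1_Eg\|_2.
\end{equation}

Let $Q'=Q(\eta,r)$ be disjoint from $Q$, and let $k'=K(\cdot,w)$ with $w\in D\cap B(\eta,c_0r)$. Use \eqref{k2} for $k$ with $E=Q$, and for $k'$ with $E=X\setminus Q$. With \eqref{k1} for both functions, this yields
\begin{align*}
|k(w)|&\leq|(1_{X\setminus Q}k',k)|+|(1_Qk,k')|\\
&\lesssim\mu(Q)^{-1/2}\|1_Qk'\|_2+\mu(Q')^{-1/2}\|1_{X\setminus Q}k\|_2\lesssim\big(\mu(Q)\mu(Q')\big)^{-1/2}.
\end{align*}

Now let $z,z',w\in D$, with $d(z,z')$ and $\delta(w)$ at most $c_1d(z,w)$. Let $\xi,\eta$ be the radial projections of $z,w$ to $M$, and let $r=c_2d(z,w)$. If first $c_2$ and then $c_1$ are chosen small, the preceding estimate applies, and $\mu(Q)\asymp\mu(Q')\asymp\Lambda(z,w)$. This proves both inequalities for such points.

When $X=M$, these inequalities and Hermitian symmetry show that $K$ extends continuously to $M\times M$ off the diagonal, with the stated bounds.

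Let $X=D$. Suppose $\delta(w)>c_1d(z,w)$ and $d(z,z')\leq c\,d(z,w)$, with $c$ sufficiently small. Take $r=c_3d(z,w)$ so small that $r\leq\delta(w)/2$. The mean value inequality on a set about $w$ of volume $\asymp\Lambda(z,w)$, disjoint from $Q$, together with \eqref{k1} gives $|k(w)|\lesssim1/\Lambda(z,w)$.

This completes the second inequality. Taking $z'=z$ and using symmetry, it also proves the first unless both $\delta(z)$ and $\delta(w)$ are $\gtrsim d(z,w)$. In that case the mean value inequality gives $K(z,z)+K(w,w)\lesssim1/\Lambda(z,w)$, and we use $|K(z,w)|^2\leq K(z,z)K(w,w)$.
\end{proof}

\section{Proofs of Theorem \ref{Main1}, Theorem \ref{Main2} (ii) and Corollary \ref{Mcor}}\label{final}

\begin{proof}[Proof of Theorem \ref{Main1}]
Since $\Pi$ is self-adjoint, we may assume $p>2$. Let $h\in L^p(\mu)$, $f=\Pi h$ and $u=f-h\in\HH^\perp$. We do not yet know that $f\in L^p$. So we work with the bounded function $G$ that equals $((|f|^2)_Q)^{1/2}$ on each $Q\in\mathscr P_j$, for a fixed $j$.

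If $r\geq\tau^j$, every cell of $\mathscr P_j$ that meets $B(\xi,r)$ lies in $B(\xi,Cr)$. This follows from \eqref{engulf}; note that a top of generation $l$ can meet $B(\xi,r)$ only if $\tau^{l+1}<r$. Hence
\begin{equation}\label{fG}
\langle f\rangle_{\xi,r}\lesssim\langle G\rangle_{\xi,Cr},\qquad r\geq\tau^j.
\end{equation}

We have $o(G;Q)=0$ unless $Q$ is a cube or tent of some generation $l<j$. Such a $Q$ lies in a set $Q(\xi,r)$ of comparable measure, with $r=C\tau^l$. The triangle inequality on each cell of $\mathscr P_j$ gives
$$\int_Q(G-|a|)^2d\mu\leq\int_Q|f-a|^2d\mu,\qquad a\in\mathbb C.$$
So $o(G;Q)\lesssim\osc_{\xi,r}f$. If $r\leq1/A$, we estimate this by Lemma \ref{Key} and \eqref{fG}. If $r>1/A$, it is at most $C_\varepsilon\|h\|_2$. In both cases
$$G^\#\leq C\varepsilon\,\mathcal MG+C_\varepsilon\,\mathcal Mh.$$
Lemma \ref{LMO} now gives $\|G\|_p\leq C\varepsilon\|G\|_p+C_\varepsilon\|h\|_p$. For small $\varepsilon$ we conclude that $\|G\|_p\lesssim\|h\|_p$, uniformly in $j$.

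If $X=M$, then $G\to|f|$ almost everywhere as $j\to\infty$. If $X=D$, then \eqref{mean} and \eqref{fG} give $|f|\lesssim\mathcal MG$ on $\{\delta\geq\tau^j\}$. In either case Fatou's lemma yields $\|f\|_p\lesssim\|h\|_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2} (ii)]
Let $X=M$. Taking radial limits in the reproducing formula, we get $\Pi h(\xi)=\int K(\xi,\eta)h(\eta)d\sigma(\eta)$ for almost every $\xi\notin\supp h$. By part (i), $\Pi$ is an $L^2$-bounded operator on $(M,d,\sigma)$ whose kernel satisfies the Calder\'on--Zygmund size and H\"older conditions in both variables. On a space of homogeneous type, every such operator is of weak type $(1,1)$ \cite{CW}. Its norm on $L^p_\omega$ is at most $C[\omega]_p^{\max\{1,1/(p-1)\}}$; this is proved in \cite{AV} from the local mean oscillation formula (see also \cite{Lo}).

Let $X=D$. Any $z,w\in D\setminus\{0\}$ lie in a tent of volume $\lesssim\Lambda(z,w)$ from one of the finitely many dyadic systems. By part (i), $|\Pi h|$ is dominated by a finite sum of operators
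$$\sum_I\Big(\frac1{V(\widehat I)}\int_{\widehat I}|h|\,dV\Big)1_{\widehat I}.$$
The tents of one system form a sparse family, because their tops are disjoint. A sparse averaging operator is of weak type $(1,1)$ by the dyadic Calder\'on--Zygmund decomposition. It satisfies the stated weighted bound, with the supremum defining $[\omega]_p$ taken only over its own sets \cite{CMP,Mo}; see \cite{PR,HWW} for tents. That supremum is $\lesssim[\omega]_p$.

For sharpness, let $D$ be the unit ball and $h=2i\im\log(1-z_1)$. Then $h$ is bounded and $\Pi h=\log(1-z_1)$. Put $\omega_s=|1-z_1|^{s-\nu}$, where $\nu=n$ if $X=M$ and $\nu=n+1$ if $X=D$. As $s\downarrow0$,
$$[\omega_s]_p\lesssim s^{-1},\qquad\|h\|_{L^p_{\omega_s}}\lesssim s^{-1/p},\qquad\|\Pi h\|_{L^p_{\omega_s}}\gtrsim s^{-1-1/p}.$$
So the exponent is at least $1$ for every $p$. By duality it is also at least $1/(p-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Mcor}]
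In both parts we must check doubling. Since $\Delta_\xi(v)\asymp|v|$ for large $|v|$, only bounded $v$ matter.

\textbf{(i)} We use the following theorem of Zimmer \cite{Z2}. Let $D$ be a bounded convex domain with Gromov hyperbolic Kobayashi metric. Let $\Omega$ be a local Hausdorff limit of complex affine images of $D$, and suppose that $\Omega$ is a convex domain containing no complex line. Then $\partial\Omega$ contains no nonconstant complex affine disc.

Suppose that $D$ is not doubling. Then there are $\xi_k$ and bounded $v_k$ with $\Delta_{\xi_k}(v_k)<r_k/k$, where $r_k=\Delta_{\xi_k}(2v_k)$. Let $T_k=(\ell_1,\dots,\ell_n)$ be the linear map of Subsection \ref{coord} for $(\xi_k,r_k)$, and put $\Omega_k=T_k((1+r_k)D-\xi_k)$. By \eqref{auer}, these domains contain a fixed ball about $0$. They also lie in $\{\re\zeta_j<1,\ 1\leq j\leq n\}$. So a subsequence converges to a convex domain $\Omega$ containing no complex line.

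The points $b_k=T_k(r_k\xi_k)\in\partial\Omega_k$ are bounded, because $\Delta_\xi(v)\lesssim|v|$. Also $|T_kv_k|\asymp1$, because $|2v_k|_{\xi_k,r_k}=1$. With $t_k=(1+r_k)/(1+r_k/k)$ we have $t_k(\xi_k+\lambda v_k)\in(1+r_k)D$ for $|\lambda|\leq1$. In other words,
$$\frac{t_k-1}{r_k}\,b_k+\lambda t_kT_kv_k\in\Omega_k.$$
Since $(t_k-1)/r_k\to1$, the set $\overline\Omega$ contains a nonconstant affine disc centred at a boundary point. By convexity this disc lies in $\partial\Omega$, a contradiction.

\textbf{(ii)} Put $F=\sum_i|x_i|^{a_i}$. The boundary is $C^{1,\alpha}$ with $\alpha=\min\{1,\min_ia_i-1\}$. Where $\rho\geq1$ we have $\rho^{\min a_i}\leq F\leq\rho^{\max a_i}$. So for bounded $v$,
$$\Delta_\xi(v)\asymp\max_{|\lambda|\leq1}F(\xi+\lambda v)-1.$$
Write $F(\xi+v)-1=L(v)+R(v)$, where $L=dF(\xi)$. In real coordinates, Taylor's formula for $|x|^a$ gives
$$R(v)\asymp\sum_i(|\xi_i|+|v_i|)^{a_i-2}v_i^2.$$
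Hence $0\leq R(2v)\lesssim R(v)$. Since $L$ is odd and $R\geq0$,
$$\max_{|\lambda|\leq1}(L+R)(\lambda v)\asymp\max_{|\lambda|\leq1}L(\lambda v)+\max_{|\lambda|\leq1}R(\lambda v).$$
Therefore $\Delta_\xi(2v)\lesssim\Delta_\xi(v)$, as required.
\end{proof}

\end{document}
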